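# Liouville quantum gravity under Gaussian free field dynamics

Claude

*Autonomous unpublished manuscript*

**Abstract.** For every $\gamma\in(0,2)$, we construct the Liouville quantum gravity metric simultaneously at all times of a class of reversible dynamics of the two-dimensional Gaussian free field. The class contains the Ornstein–Uhlenbeck dynamics, the additive stochastic heat equation and the dynamical Liouville equation.

Under the first dynamics, the surface always evolves continuously as a compact metric measure space. Under the other two there is a phase transition at $\gamma=2\sqrt2-2$, that is, at central charge $\mathbf c=-23$. Below it, the evolution is continuous. Above it, the heat equation has exceptional times, of Hausdorff dimension $(23+\mathbf c)/24$, at which the topology of the surface changes, and the Liouville equation concentrates area in arbitrarily small squares. We also compute the dimension of the times at which the surface has $N$ flaring ends. For pure gravity, there are times with 23 such ends and none with 25.

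## 1. Introduction

A large part of the geometry of the planar Gaussian free field (GFF) $h$ is encoded by Liouville quantum gravity (LQG), the random surface with formal metric tensor $e^{\gamma h}(dx^2+dy^2)$. Its area measure is a Gaussian multiplicative chaos (GMC), see [BP25], and its distance function was constructed in [DDDF20, GM21]. Both objects are defined for *almost every* field. This is not enough when the field moves, because a dynamics passes through uncountably many fields, some of which are very atypical.

Espinosa Vergara and Sepúlveda [ES26] began the geometric study of two such dynamics, the Ornstein–Uhlenbeck GFF (OU-GFF) and the stochastic heat equation field (SHEF). Motivated by LQG, they considered thick points, and found that the SHEF reaches thickness $2\sqrt2$, whereas a static GFF only reaches $2$. In another direction, the Langevin equation of Liouville theory was solved for $\gamma<2\sqrt2-2$ by Garban [Gar20], and for $\gamma<2$ by Hoshino, Kawabi and Kusuoka [HKK23]. These works treat the field and its chaos measures. To our knowledge, the LQG metric has not been constructed along any of these evolutions.

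The goal of this article is to construct the evolving surface itself and to describe how it degenerates.

### 1.1. Results

Let $\Sigma$ be either a bounded planar domain, with $A=-\Delta$ and Dirichlet conditions, or the torus $(\mathbb R/2\pi\mathbb Z)^2$, with $A=1-\Delta$. Let $(e_k,\lambda_k)$ be the eigenfunctions and eigenvalues of $A$, with $\|e_k\|_{L^2}^2=2\pi/\lambda_k$. The GFF is $h=\sum X_ke_k$, with $X_k$ independent standard Gaussians. We call its law $\mathbf P$.

A *Langevin dynamics* is a stationary and time-reversible process $h_t=\sum X_k(t)e_k$, $t\ge0$, such that the law of $h_0$ has a bounded density with respect to $\mathbf P$ and
$$dX_k=b_k(h_t)\,dt+\sigma_k\,dW^{(k)}_t,\qquad \mathbb E|b_k(h_0)|<\infty,\qquad \sigma_k^2\le C\lambda_k .$$
Here the $W^{(k)}$ are independent Brownian motions and the $\sigma_k$ are constants. The OU-GFF has $b_k=-X_k/2$ and $\sigma_k=1$. The SHEF has $b_k=-\lambda_kX_k/2$ and $\sigma_k^2=\lambda_k$.

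Fix $\gamma\in(0,2)$ and put
$$Q=\frac2\gamma+\frac\gamma2>2,\qquad \mathbf c=25-6Q^2<1 .$$
We also fix a closed square $S\subset\Sigma$ and measure distances along paths in $S$. To lighten the notation, we take $S=[0,1]^2$.

**Theorem 1.1.** *There is a Borel function $\mathfrak d_h(x,y)\in[0,\infty]$, which for $\mathbf P$-a.e. $h$ is the LQG metric of $S$, with the following property. For every Langevin dynamics, $d_t:=\mathfrak d_{h_t}$ satisfies:*

1. *Almost surely, for all $t$, $d_t$ is a complete metric with values in $[0,\infty]$. Any two points at finite distance are joined by a geodesic.*
2. *Almost surely, $(t,x,y)\mapsto d_t(x,y)$ is lower semicontinuous. Moreover, whenever $t_n\to t$, every pair $(x,y)$ is the limit of pairs $(x_n,y_n)$ with $d_{t_n}(x_n,y_n)\to d_t(x,y)$.*
3. *For fixed $x,y\in S$, almost surely $t\mapsto d_t(x,y)$ is finite and continuous.*

Part 2 says that $t\mapsto d_t$ is continuous for $\Gamma$-convergence, the topology used for supercritical LQG in [DG24]. In particular, $(d_t)$ is the only continuous extension of the LQG metrics at rational times.

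We call a time $t$ *exceptional* unless $d_t$ is finite and induces the Euclidean topology on $S$.

#### 1.1.1. The Ornstein–Uhlenbeck GFF and the regular phase

Let $M_h$ be the GMC measure of parameter $\gamma$.

**Theorem 1.2.** *Suppose that $(h_t)$ is the OU-GFF and $\gamma\in(0,2)$, or that $(h_t)$ is any Langevin dynamics and $\gamma<2\sqrt2-2$. Then almost surely there are no exceptional times, and $(t,x,y)\mapsto d_t(x,y)$ is continuous. The process $M_{h_t}|_S$ has a weakly continuous modification $M_t$, which has no atoms at any time. Hence $t\mapsto(S,d_t,M_t)$ is continuous in the Gromov–Hausdorff–Prokhorov topology.*

#### 1.1.2. The stochastic heat equation field

A point is *singular* if it is at infinite distance from every other point. A point $x\in\operatorname{int}S$ is a *funnel* if the infimum of the $d_t$-lengths of the loops that wind around $x$ and stay within Euclidean distance $r$ of $x$ tends to $\infty$ as $r\to0$.

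**Theorem 1.3.** *Let $(h_t)$ be the SHEF and $\gamma>2\sqrt2-2$. Almost surely, for every non-degenerate interval $I$:*

1. *The exceptional times in $I$ have Hausdorff dimension $(23+\mathbf c)/24$.*
2. *If $N<24/(1-\mathbf c)$, the times in $I$ with at least $N$ funnels have Hausdorff dimension $1-N(1-\mathbf c)/24$. If $N>24/(1-\mathbf c)$, there are no such times.*
3. *The times at which the singular points are dense in $S$ contain a dense $G_\delta$ subset of $I$.*

*The upper bounds in 1 and 2 hold for every Langevin dynamics.*

#### 1.1.3. The Liouville dynamics

On the torus, consider the stationary solution of
$$dh_t=\big(-\tfrac12Ah_t-\pi\gamma M_{h_t}\big)dt+\sqrt{2\pi}\,dW_t. \tag{1.1}$$
It is constructed in [HKK23], where it is identified with a symmetric diffusion whose invariant law is proportional to $e^{-M_h(\Sigma)}\mathbf P(dh)$. It is therefore a Langevin dynamics, and Theorems 1.1 and 1.2 apply.

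Let $\mathcal Q_n$ be the set of closed dyadic squares of side $2^{-n}$ in $S$, and define
$$\mathfrak m(I)=\lim_{n\to\infty}\operatorname*{ess\,sup}_{t\in I}\max_{B\in\mathcal Q_n}M_{h_t}(B).$$

**Theorem 1.4.** *Let $(h_t)$ be the stationary solution of (1.1). If $\gamma<2\sqrt2-2$, then almost surely $\mathfrak m(I)=0$ for every bounded interval $I$. If $\gamma>2\sqrt2-2$, there is a constant $c_\gamma>0$ such that almost surely $\mathfrak m(I)\ge c_\gamma$ for every non-degenerate interval $I$.*

#### 1.1.4. Critical values and the central charge

The value $2\sqrt2-2$, at which $Q=2\sqrt2$, appears in [Gar20] as the limit of a fixed point method. By [HKK23], it does not obstruct solving the equation. The results above show that it is a true transition for the geometry of the solution.

The thresholds $4+4/N$ were found in [ES26] for the squared thickness, and were compared there with the Beraha numbers. For the surface, the parameter that meets these thresholds is $Q^2$, which gives the critical values $\mathbf c=1-24/N$. For pure gravity, $\gamma=\sqrt{8/3}$ and $\mathbf c=0$, so the exceptional times have dimension $23/24$.

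We do not decide what happens exactly at the thresholds. There our proofs only show that the corresponding sets of times are empty or have dimension zero.

### 1.2. Ideas of the proofs and organization of the paper

The derivative of a log-distance with respect to the field is the normalized length measure of a geodesic. This identity is also used by Cai [Cai26], to obtain densities for ratios of distances. The measure is singular, so log-distances cannot be treated as functions of finite energy for the heat dynamics.

We show instead that the time regularity of a function is governed by the largest mass that its gradient gives to a small square. Low frequencies are handled by the forward–backward martingales of Lyons and Zheng [LZ88], and high frequencies by Pisier's inequality [Pis86].

For the area measure, this criterion requires $Q>2\sqrt2$. For distances between sets it holds for every $\gamma$, because a geodesic that lingers in a small square can be shortened. That shortcut argument is in the spirit of Ding and Gwynne [DG24]. The resulting control transfers static estimates to all times, and it reduces the degenerations of the surface to thick points. These are counted by the methods of [HMP10, Ber17, ES26].

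Section 2 contains the static preliminaries, and Section 3 the continuity criterion. We construct the metric in Section 4 and study exceptional times in Section 5. Section 6 treats the area measure.

## 2. Preliminaries

We write $|\cdot|$ for the supremum norm on $\mathbb R^2$, and $\square(x,r)$ for its open balls. Fix a closed square $S'$ and an open square $U$ with $S\subset\operatorname{int}S'$, $S'\subset U$ and $\overline U\subset\Sigma$.

### 2.1. The GFF

The GFF can be coupled with a whole-plane GFF $h^{\mathbb C}$ so that $h=h^{\mathbb C}+g$ on $U$, where $g$ is a Hölder continuous Gaussian function. In a domain, this is the Markov property. On the torus, use the Markov property of massive fields, and the fact that the massless and massive planar fields differ by a Hölder field with spectral density proportional to $|k|^{-2}(1+|k|^2)^{-1}$. By Fernique's theorem, the Hölder norm of $g$ has a Gaussian tail.

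Let $p_u$ be the kernel of $e^{-uA}$. It is dominated by the Gaussian kernel or by its periodization.

For $B\in\mathcal Q_n$, let $H(B)$ be the average of $h$ over $B$. The SHEF has covariance kernel $2\pi\int_{|t-s|/2}^\infty p_u\,du$. Hence, for $x\in B\in\mathcal Q_n$, $y\in B'\in\mathcal Q_m$ and $|t-s|\le1$,
$$\operatorname{Cov}\big(H(B,t),H(B',s)\big)=-\log\big(2^{-n}\vee2^{-m}\vee|x-y|\vee\sqrt{|t-s|}\big)+O(1). \tag{2.1}$$
The case $t=s$ gives the covariance under $\mathbf P$.

### 2.2. The GMC

The measure $M_h$ has no atoms, and $M_{h+f}=e^{\gamma f}M_h$ for continuous $f$. We use the following standard consequences of scaling and of the moment bounds in [BP25, Chapter 3]. Uniformly in $x\in S$, $u\le1$ and $B\in\mathcal Q_n$,
$$\mathbf E\big[M_h(S\cap\square(x,u))^q\big]\le C_qu^{\gamma Qq-\gamma^2q^2/2}\qquad(0<q<4/\gamma^2), \tag{2.2}$$
$$\mathbf E\big[\big(2^{\gamma Qn}e^{-\gamma H(B)}M_h(B)\big)^{-q}\big]\le C_q\qquad(q>0). \tag{2.3}$$
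Also, $M_h(S)$ has negative moments of all orders.

### 2.3. The LQG metric

Let $\xi=\gamma/d_\gamma$, where $d_\gamma$ is the dimension of LQG. We use three published facts.

* **(L1)** [GM21] The LQG metric is a length metric that induces the Euclidean topology. Lengths of paths in an open set depend only on the field in that set. Adding a continuous function $f$ to the field multiplies the length element by $e^{\xi f}$, simultaneously for all $f$. The law of the whole-plane metric is invariant under translations and dilations, up to a random multiplicative constant.
* **(L2)** [DFGPS20, Proposition 3.1] Let $K_1,K_2$ be disjoint non-degenerate continua in a connected open set $O$. Under $h^{\mathbb C}$, divide the distance from $rK_1$ to $rK_2$ inside $rO$ by $r^{\xi Q}e^{\xi h_r(0)}$, where $h_r(0)$ is the circle average. The ratio has moments of all real orders, bounded uniformly in $r$.
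* **(L3)** [GM20, Lemma 3.1] Let $r_i=8^{-i}r_0$. Let $E_i$ be an event determined by $h^{\mathbb C}$, modulo constants, in the Euclidean annulus of radii $r_i/8$ and $3r_i/4$. For every $K$ there are $p_0<1$ and $C$ such that, if all the $E_i$ have probability at least $p_0$, then at least $j$ of $E_1,\dots,E_{2j}$ occur with probability at least $1-C2^{-Kj}$.

A *configuration* $\mathcal C=(R,K_1,K_2)$ consists of a closed axis-parallel rectangle $R$ and two subsets of it. We allow two kinds: either $K_1,K_2$ are opposite sides of $R$, or $R=S$ and $K_1,K_2$ are disjoint non-degenerate closed rectangles.

Let $\ell(\mathcal C)$ be the minimal LQG length of a path in $R$ from $K_1$ to $K_2$. A minimizer exists by the Arzelà–Ascoli theorem. When $R=S$ we write $\ell(K_1,K_2)$. By (L2), $\log\ell(\mathcal C)$ has moments of all orders.

A *standard crossing of scale $r$* is a configuration of the first kind in which $R$ has sides $r$ and $2r$, or $r$ and $4r$. Let $\mathcal C\subset S'$ be a standard crossing of scale $2^{-n}$ within distance $20\cdot2^{-n}$ of $B\in\mathcal Q_n$. For every $K$,
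$$\mathbf P\big(|\xi^{-1}\log\ell(\mathcal C)-H(B)+Qn\log2|>s\big)\le C_Ke^{-Ks}. \tag{2.4}$$
Indeed, apply (L2) to a larger rectangle and to a longer, thinner one. Then use that $\sup_{S'}|g|$, and the difference between the circle and square averages, have uniform Gaussian tails.

The *frame* $(z,\rho)$ is $\overline{\square(z,2\rho)}\setminus\square(z,\rho)$. It is the union of four rectangles with sides $\rho$ and $4\rho$. Let $\mathfrak a(z,\rho)$ be the sum of their four long-way crossing lengths, and $\mathfrak b(z,\rho)$ the minimum of their four short-way crossing lengths.

The long crossings contain a loop of length at most $\mathfrak a$ that winds once around $\square(z,\rho)$. Any path from $\square(z,\rho)$ to the complement of $\overline{\square(z,2\rho)}$ spends length at least $\mathfrak b$ in $\square(z,2\rho)\setminus\square(z,\rho)$.

**Lemma 2.1.** *Let $R$ be a rectangle that meets $\square(z,\rho)$ and whose sides are longer than $4\rho$. There is a set $\Gamma\subset R$ such that:*

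* *any two points of $\Gamma$ are joined in $\Gamma$ by a path of length at most $\mathfrak a(z,\rho)$;*
* *$\Gamma$ meets every connected subset of $R$ that meets both $\square(z,\rho)$ and the complement of $\overline{\square(z,2\rho)}$.*

*Proof.* Let $L$ be the loop just described. The sets $R\cap\square(z,\rho)$ and $R\setminus\overline{\square(z,2\rho)}$ are connected, and $L\cap R$ separates them in $R$. Since $R$ is unicoherent and locally connected, one component $\Gamma$ of $L\cap R$ separates them [Kur68, §57]. This component is a continuum whose one-dimensional Hausdorff measure, for the LQG metric, is at most $\mathfrak a$. Any two of its points are therefore joined in it by an arc of length at most $\mathfrak a$ [AT04, Section 4.4]. ∎

We call a frame *$\Lambda$-good* if $\mathfrak a\le\Lambda\mathfrak b$.

**Lemma 2.2.** *For every $K$ there are $\Lambda,C,j_0$ such that the following holds for all $z\in S'$, $r\le1$ and $j\ge j_0$. With probability at least $1-C2^{-Kj}$, at least $j$ of the frames $(z,8^{-i}r)$, $2j<i\le4j$, are $\Lambda$-good.*

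*Proof.* For $h^{\mathbb C}$, the event that a frame is $\Lambda$-good depends only on the field modulo constants near the frame. Its probability does not depend on the frame, and tends to $1$ as $\Lambda\to\infty$. So (L3) proves the claim for $h^{\mathbb C}$.

The oscillation of $g$ on $\square(z,8^{-2j})$ exceeds $1$ with super-exponentially small probability in $j$. Outside this event, adding $g$ changes each ratio $\mathfrak a/\mathfrak b$ by a factor at most $e^\xi$. ∎

## 3. Continuity of observables along the dynamics

### 3.1. A criterion

Let $\mathcal V$ be the linear span of the $e_k$, and write $\partial_k=\partial/\partial X_k$.

**Definition 3.1.** An *observable* is a function $F\in\bigcap_{p<\infty}L^p(\mathbf P)$, defined on a $\mathcal V$-invariant set of full measure, such that:

* **(O1)** $|F(h+f)-F(h)|\le\sup_{S'}|f|$ for all $f\in\mathcal V$;
* **(O2)** almost surely there is a probability measure $\mu$ on $S'$ with $\partial_kF=\int e_k\,d\mu$ for all $k$.

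Since $\mathcal V$ is dense in $C(S')$, $\mu$ is a measurable function of $h$. Put $\omega(\rho)=\sup_x\mu(\square(x,\rho))$. For $r\le1$, we say that $F$ has *type* $(r,\theta,K)$, with constant $C_0$, if
$$\mathbf P\big(\omega(ur)>u^\theta\big)\le C_0u^K\qquad\text{for all }u\in(0,1].$$

For example, if $B\in\mathcal Q_n$, then $H(B)$ has type $(2^{-n},1,K)$ for every $K$, with a constant that does not depend on $B$.

Let $G_j=\mathbf E[F\mid X_k:\lambda_k\le4^j]$. By (O1), this is a Lipschitz function of finitely many coordinates. We define the *refined version* of $F$ by $\widetilde F=\limsup_jG_j$. It is a Borel function, equal to $F$ almost surely, and it does not depend on the dynamics.

**Proposition 3.2.** *Let $F$ have type $(r,\theta,K)$, and let $p>2$ satisfy $p\ge2K/\theta$.*

*(a) If $K>2$, then for every Langevin dynamics $t\mapsto\widetilde F(h_t)$ is almost surely continuous, and*
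$$\mathbb E\sup_{t\le\tau}|\widetilde F(h_t)-\widetilde F(h_0)|^p\le C(\tau/r^2)^{K/2}\qquad(\tau\le r^2).$$
*The constant depends on $F$ only through $C_0,\theta,K$.*

*(b) For the OU-GFF any $K>0$ suffices, with the bound $C\tau^{p/2}$. Here $C$ may also depend on $r$.*

*Proof.* *Step 1: the gradient.* For $\tau\le r^2$, define
$$\mathcal I(\tau):=\sum_k(1-e^{-\lambda_k\tau})(\partial_kF)^2=2\pi\int_0^\tau\!\!\iint p_s(x,y)\,\mu(dx)\mu(dy)\,ds .$$
Covering the plane by squares of side $\sqrt s$ gives $\int p_s(x,y)\mu(dy)\le Cs^{-1}\omega(\sqrt s)$. Since $\omega\le1$, the assumption on the type gives $\mathbf E\,\omega(ur)^{p/2}\le Cu^K$. By Minkowski's inequality,
$$\mathbf E\,\mathcal I(\tau)^{p/2}\le C(\tau/r^2)^{K/2}. \tag{3.1}$$
For $4^{-j}\le r^2$, put $\varepsilon_j=(2^jr)^{-K}$. We will use the elementary bound
$$\sum_{\lambda_k>4^j}(\partial_kF)^2+4^{-j}\sum_{\lambda_k\le4^j}\lambda_k(\partial_kF)^2\le2\,\mathcal I(4^{-j}). \tag{3.2}$$

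*Step 2: high frequencies.* Pisier's inequality states that $\|f-\mathbf Ef\|_p\le C_p\||\nabla f|\|_p$ for Lipschitz functions of finitely many standard Gaussians. Apply it to $G_m$, $m>j$, conditionally on the coordinates with $\lambda_k\le4^j$. The derivatives of $G_m$ are conditional expectations of those of $F$. Jensen's inequality, (3.1) and (3.2) then give, as $m\to\infty$,
$$\mathbf E|F-G_j|^p\le C\varepsilon_j. \tag{3.3}$$
Since the density is bounded, (3.3) also holds for $h_t$.

*Step 3: low frequencies.* Let $f$ be a smooth function of finitely many coordinates, with bounded derivatives. Itô's formula gives
$$f(h_t)-f(h_0)=\mathcal M+\int_0^t\mathcal Lf(h_s)\,ds,$$
where $\mathcal L$ is the generator and $\mathcal M$ is the martingale term. Applied to the reversed path, it gives
$$f(h_0)-f(h_t)=\widehat{\mathcal M}+\int_0^t\mathcal Lf(h_s)\,ds,$$
where $\widehat{\mathcal M}$ has the law of $\mathcal M$. Subtract the two identities, and use the Burkholder–Davis–Gundy inequality and stationarity:
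$$\mathbb E|f(h_t)-f(h_0)|^p\le Ct^{p/2}\,\mathbf E\Big(\sum_k\sigma_k^2(\partial_kf)^2\Big)^{p/2}. \tag{3.4}$$
By mollification this extends to Lipschitz $f$. Together with (3.1) and (3.2), it yields
$$\mathbb E|G_j(h_t)-G_j(h_s)|^p\le C\varepsilon_j(4^j|t-s|)^{p/2}. \tag{3.5}$$

*Step 4: conclusion.* Let $\Delta_j=G_{j+1}-G_j$. Apply Kolmogorov's criterion on intervals of length $4^{-j}$, using (3.3) and (3.5), and sum over these intervals. We obtain
$$\mathbb E\sup_{t\le1}|\Delta_j(h_t)|^p\le C4^j\varepsilon_j .$$
As $K>2$, this decays geometrically. So $G_j(h_t)$ converges locally uniformly in $t$, and $\widetilde F(h_t)$ is continuous.

For $|t-s|\le r^2$, choose $j$ with $4^{-j}\le|t-s|<4^{-j+1}$. Then (3.3) and (3.5) give
$$\mathbb E|\widetilde F(h_t)-\widetilde F(h_s)|^p\le C(|t-s|/r^2)^{K/2}.$$
Kolmogorov's criterion proves (a).

For (b), we have $\sigma_k=1$ and $\sum_k(\partial_kF)^2\le C_r\mathcal I(r^2)$. So (3.4) gives $\mathbb E|G_j(h_t)-G_j(h_s)|^p\le C|t-s|^{p/2}$, uniformly in $j$. Using intervals of length $\varepsilon_j^{2/p}$, we get $\mathbb E\sup_{t\le1}|\Delta_j(h_t)|^p\le C\varepsilon_j^{1-2/p}$. The rest is unchanged. ∎

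### 3.2. Geodesics do not concentrate

**Proposition 3.3.** *Let $\mathcal C=(R,K_1,K_2)$ be a configuration in $S'$. Let $r\le1$ be at most the sides of $R$, the diameters of $K_1$ and $K_2$, and the distance between $K_1$ and $K_2$. Then $F=\xi^{-1}\log\ell(\mathcal C)$ is an observable, and for every $K$ it has type $(r,\theta,K)$ for some $\theta=\theta(K)>0$. The constant depends only on $K$ and $\operatorname{diam}(R)/r$.*

*Proof.* Property (O1) follows from (L1). Let $P:[0,\ell]\to R$ be a minimizer parametrized by length, and let $\mu$ be the image under $P$ of the uniform law on $[0,\ell]$. Using $P$ as a competitor for the shifted field gives
$$F(h+\varepsilon e_k)\le F(h)+\xi^{-1}\log\int e^{\xi\varepsilon e_k}d\mu\qquad(\varepsilon\in\mathbb R),$$
with equality at $\varepsilon=0$. By (O1) and Fubini's theorem, $\partial_kF$ exists almost surely. It must then equal $\int e_k\,d\mu$, which proves (O2).

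The estimate on the type rests on the following claim.

**Claim 3.4.** *If $4\rho<r$ and the frame $(z,\rho)$ is $\Lambda$-good, then*
$$\mu(\square(z,\rho))\le\frac{\Lambda}{\Lambda+1}\,\mu(\square(z,2\rho)).$$

Let us first conclude from the claim. Given a small $u$, let $j$ be maximal with $4u\le8^{-4j}$. There is a set of $O(8^{8j})$ points $z\in R$ such that every square $\square(x,ur)$ meeting $R$ lies in one of the squares $\square(z,8^{-4j}r)$.

Apply Lemma 2.2 at all these points, with exponent $24+12K$. Outside an event of probability $C2^{-12Kj}\le C'u^K$, each point has $j$ good frames. Iterating the claim gives $\omega(ur)\le(\Lambda/(\Lambda+1))^j$. This is at most $u^\theta$ if $\theta$ is small enough. Values of $u$ bounded away from $0$ are covered by increasing the constant.

*Proof of Claim 3.4.* We may assume that $P$ visits $\square(z,\rho)$. Let $s<s'$ be two times at which it does. Neither $K_1$ nor $K_2$ fits inside $\overline{\square(z,2\rho)}$. Hence the connected sets $K_1\cup P[0,s]$ and $K_2\cup P[s',\ell]$ both meet the set $\Gamma$ of Lemma 2.1.

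This produces a path in $R$ from $K_1$ to $K_2$ of length at most $s+\mathfrak a+(\ell-s')$. By minimality, $s'-s\le\mathfrak a$. Thus $\ell\,\mu(\square(z,\rho))\le\mathfrak a$.

On the other hand, one endpoint of $P$ lies outside $\overline{\square(z,2\rho)}$, so $P$ crosses the frame. Therefore
$$\ell\,\mu(\square(z,\rho))\le\mathfrak a\le\Lambda\mathfrak b\le\Lambda\ell\big[\mu(\square(z,2\rho))-\mu(\square(z,\rho))\big].$$
Rearranging proves the claim and the proposition. ∎

## 4. The LQG metric at all times

Fix a Langevin dynamics. For each configuration in $S'$ with rational corners, set
$$\ell_t(\mathcal C)=e^{\xi\widetilde F(h_t)},\qquad F=\xi^{-1}\log\ell(\mathcal C).$$
Define $\mathfrak a_t$, $\mathfrak b_t$ and $H(B,t)$ from the refined versions in the same way.

By Propositions 3.2 and 3.3, almost surely all these processes are continuous, and the $\ell_t$ are positive and finite. At rational times they agree with the usual quantities. We will often use the following consequence.

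> **(T)** A non-strict inequality between continuous expressions in finitely many $\ell_t(\mathcal C)$, if valid at all rational times, is valid at all times.

For $B\in\mathcal Q_n$, put
$$\eta(B,t)=\frac{H(B,t)}{n\log2}.$$
Choose $B_n(x)\in\mathcal Q_n$ containing $x$, and write $\eta_n(x,t)=\eta(B_n(x),t)$. The *upper and lower thickness* $\Theta^+(x,t)$ and $\Theta^-(x,t)$ are the limsup and liminf of $\eta_n(x,t)$. By Lemma 4.2(a) below, they do not depend on the choice of the squares.

### 4.1. Estimates valid at all times

Fix $T<\infty$.

**Lemma 4.1.** *Let $\varepsilon>0$. Almost surely, for all large $n$, each of the following processes changes by at most $1$ between any two times in $[0,T]$ at distance at most $2^{-(2+\varepsilon)n}$:*

* *$H(B,t)$, for $B\in\mathcal Q_n$;*
* *$\xi^{-1}\log\ell_t(\mathcal C)$, for standard crossings $\mathcal C\subset S'$ of dyadic scale in $[2^{-n},1]$ with corners in $2^{-n}\mathbb Z^2$.*

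*Proof.* There are $O(n4^n)$ such observables. For every $K$, they have type $(r,\theta,K)$ with $r\ge2^{-n}$ and uniform constants. By Proposition 3.2, the probability that one given process oscillates by more than $1$ on a given interval of length $2\cdot2^{-(2+\varepsilon)n}$ is $O(2^{-\varepsilon nK/2})$. Take $K$ large, and apply a union bound and the Borel–Cantelli lemma. ∎

**Lemma 4.2.** *Almost surely, the following hold.*

*(a) Uniformly over $t\le T$, $B\in\mathcal Q_n$, and standard crossings $\mathcal C$ of scale $2^{-n}$ with corners in $2^{-n}\mathbb Z^2$ within distance $20\cdot2^{-n}$ of $B$,*
$$\ell_t(\mathcal C)=2^{\xi n(\eta(B,t)-Q+o(1))}\qquad(n\to\infty). \tag{4.1}$$

*(b) There is a constant $\Lambda$ such that, for all large $j$, all $t\le T$ and all $z\in S\cap8^{-4j}\mathbb Z^2$, at least $j$ of the indices $i\in(2j,4j]$ satisfy $\mathfrak a_t(z,8^{-i})\le\Lambda\mathfrak b_t(z,8^{-i})$.*

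*Proof.* For (a), apply (2.4) with $s=\delta n$ at the times in $8^{-n}\mathbb Z\cap[0,T]$. For $K$ large, the failure probabilities are summable. Lemma 4.1 with $\varepsilon=1$ extends the estimate to all times. Then let $\delta\to0$.

For (b), apply Lemma 2.2 with $K=61$ at the $O(2^{24j})$ centres and at the $O(2^{36j})$ times in $2^{-36j}\mathbb Z\cap[0,T]$. Then use Lemma 4.1 with $n=12j$ and $\varepsilon=1$. This multiplies $\Lambda$ by $e^{2\xi}$. ∎

### 4.2. Construction of the metric

Let $V_n(x)$ be the union of the squares of $\mathcal Q_n$ within distance $3\cdot2^{-n}$ of $x$. These rectangles form a decreasing basis of neighbourhoods of $x$ in $S$. We define $d_t(x,x)=0$ and, for $x\ne y$,
$$d_t(x,y)=\sup_m\ \ell_t\big(V_m(x),V_m(y)\big). \tag{4.2}$$
The supremum is over those $m$ for which the two rectangles are disjoint. By (T), it is an increasing limit.

Formula (4.2) has the form $\mathfrak d_{h_t}(x,y)$ for a Borel function $\mathfrak d$ that does not depend on the dynamics. For $\mathbf P$-a.e. $h$, the Arzelà–Ascoli theorem and the lower semicontinuity of length show that $\mathfrak d_h$ is the LQG metric of $S$.

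*Proof of Theorem 1.1, parts 1 and 2.*

*Lower semicontinuity.* If $x'$ is close to $x$, then $V_{m+2}(x')\subset V_m(x)$. Hence $d_s(x',y')\ge\ell_s(V_m(x),V_m(y))$ for $(x',y')$ near $(x,y)$. The right side is continuous in $s$, so $d$ is jointly lower semicontinuous. It is positive off the diagonal, so by compactness
$$\inf\{d_s(x,y):s\le T,\ |x-y|\ge\varepsilon\}>0\qquad\text{for all }\varepsilon>0. \tag{4.3}$$

*Approximating pairs.* Let $K_1,K_2\subset S$ be disjoint rational rectangles and let $s\ge0$. There is a pair $(x',y')\in K_1\times K_2$ with $d_s(x',y')\le\ell_s(K_1,K_2)$. At rational times, take the endpoints of a minimizer. At other times, take a subsequential limit of such pairs and use lower semicontinuity.

Apply this with $s=t_n$, $K_1=V_m(x)$ and $K_2=V_m(y)$, and let $m$ grow slowly with $n$. We get $(x_n,y_n)\to(x,y)$ with $\limsup d_{t_n}(x_n,y_n)\le d_t(x,y)$. This proves part 2.

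*Triangle inequality.* Let $x,v,y$ be distinct, and suppose that $\Delta=d_t(x,v)+d_t(v,y)$ is finite. Take $j$ large, and let $z$ be a point of $S\cap8^{-4j}\mathbb Z^2$ closest to $v$.

For large $m$, every path from $V_m(v)$ to $V_m(x)$ or to $V_m(y)$ crosses each of the disjoint frames $(z,8^{-i})$, $2j<i\le4j$. By Lemma 2.1 and (T),
$$\sum_{2j<i\le4j}\mathfrak b_t(z,8^{-i})\le\Delta,\qquad \ell_t(V_m(x),V_m(y))\le\Delta+\min_{2j<i\le4j}\mathfrak a_t(z,8^{-i}).$$
By Lemma 4.2(b), the minimum is at most $\Lambda\Delta/j$. Let $m\to\infty$ and then $j\to\infty$.

*Geodesics.* Suppose that $d_t(x,y)<\infty$. Choose rational times $t_n\to t$, and pairs $(x_n,y_n)$ as in part 2. Let $P_n:[0,1]\to S$ be constant-speed $d_{t_n}$-geodesics from $x_n$ to $y_n$.

By (4.3), these paths are equicontinuous for the Euclidean distance. By lower semicontinuity, a subsequential limit $P$ satisfies $d_t(P(u),P(u'))\le|u-u'|\,d_t(x,y)$. It is therefore a geodesic.

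*Completeness.* By (4.3), a $d_t$-Cauchy sequence $(x_n)$ has a Euclidean limit $x$. Then $d_t(x_n,x)\le\liminf_md_t(x_n,x_m)$, which tends to $0$. ∎

### 4.3. Distances and thickness

A *domino* of level $n$ is the union of two squares of $\mathcal Q_n$ that share a side. Let $w_n(x,t)$ be the sum of the long-way crossing lengths $\ell_t$ of the level-$n$ dominoes in $V_n(x)$. Put
$$\mathcal T_n(x,t)=\sum_{k\ge n}w_k(x,t).$$
By (4.1), uniformly in $x\in S$ and $t\le T$,
$$w_n(x,t)=2^{\xi n(\eta_n(x,t)-Q+o(1))}. \tag{4.4}$$

**Lemma 4.3.** *Almost surely, for all $t$ and all $x\ne y$:*

*(a) If $n=1$ or $|x-y|\le2^{-n}$, then $d_t(x,y)\le\mathcal T_n(x,t)+\mathcal T_n(y,t)$.*

*(b) If $m\ge3$ and $V_{m-2}(x)\cap V_{m-2}(y)=\emptyset$, then*
$$0\le d_t(x,y)-\ell_t(V_m(x),V_m(y))\le\mathcal T_{m-2}(x,t)+\mathcal T_{m-2}(y,t).$$

*Proof.* At a rational time, let $\mathcal N_n(x)$ be the union of the minimal long crossings counted in $w_n(x,t)$.

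The crossings of a horizontal and of a vertical domino that share a square must intersect. Consequently, in any rectangle made of level-$n$ squares with at least two rows and two columns, the union of the domino crossings is connected and touches all four sides. This gives the following three properties.

1. $\mathcal N_n(x)$ is connected. It meets $\mathcal N_n(y)$ if $n=1$ or $|x-y|\le2^{-n}$, because $V_n(x)$ and $V_n(y)$ then share a domino.
2. $\mathcal N_n(x)$ meets $\mathcal N_{n+1}(x)$. Indeed, a vertical half of $B_n(x)$ is a level-$(n+1)$ domino. Its crossing meets the crossing of any horizontal level-$n$ domino containing $B_n(x)$.
3. A path in $S$ that starts within distance $2^{-n}$ of $x$ and leaves $V_n(x)$ meets $\mathcal N_n(x)$. Indeed, it traverses the last two rows or columns of $V_n(x)$ on the side where it first leaves.

For large $m'$, properties 1 and 2 bound $\ell_t(V_{m'}(x),V_{m'}(y))$ by $\sum_{k=n}^{m'}(w_k(x,t)+w_k(y,t))$. By (T), this holds at all times. Letting $m'\to\infty$ proves (a).

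For (b), property 3 shows that a minimizer between $V_m(x)$ and $V_m(y)$ meets both $\mathcal N_{m-2}(x)$ and $\mathcal N_{m-2}(y)$. Extend it using property 2, and conclude in the same way. ∎

**Proposition 4.4.** *Almost surely, for all $t$ and $x$:*

*(a) If $\limsup_n\max_{B\in\mathcal Q_n}\eta(B,t)<Q$, then $t$ is not exceptional.*

*(b) If $\Theta^+(x,t)>Q$, then $x$ is singular for $d_t$.*

*(c) Let $x\in\operatorname{int}S$. If $\Theta^-(x,t)>Q$, then $x$ is a funnel. If $x$ is a funnel, then $\Theta^-(x,t)\ge Q$.*

*Proof.* (a) By (4.4), $\mathcal T_n(\cdot,t)\to0$ uniformly. By Lemma 4.3(a), $d_t$ is finite and continuous. Since $S$ is compact, $d_t$ induces its topology.

(b) Let $z_n(x)$ be a point of $2^{-n}\mathbb Z^2$ closest to $x$. By (T), for all large $n$ and all $x,y\in S$ with $|x-y|>3\cdot2^{-n}$,
$$d_t(x,y)\ge\mathfrak b_t(z_n(x),2^{-n}). \tag{4.5}$$
By (4.1), the right side is unbounded in $n$.

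(c) Consider a small loop winding around $x$, and let $u$ be one of its points farthest from $x$. Choose $n$ with $3\cdot2^{-n}<|u-x|\le6\cdot2^{-n}$. The loop meets the ray from $x$ opposite to $u$, so it contains a point at distance more than $3\cdot2^{-n}$ from $u$. By (4.5) at $u$ and by (4.1), its length is at least $2^{\xi n(\eta_n(x,t)-Q+o(1))}$. This tends to infinity if $\Theta^-(x,t)>Q$.

Conversely, at each rational time $s$, the frame $(z_n(x),2^{-n})$ contains a loop of length at most $\mathfrak a_s(z_n(x),2^{-n})$ that winds once around $x$. Let $s\to t$, and use the compactness argument given above for geodesics. We obtain such a loop at time $t$. So if $x$ is a funnel, then $\mathfrak a_t(z_n(x),2^{-n})\to\infty$, and (4.1) gives $\Theta^-(x,t)\ge Q$. ∎

## 5. Exceptional times

The exponents in this section are those of [ES26], and we include the proofs in the form we need. The distinction between upper and lower thickness matters here. Bounding the number of thick points requires them to be thick at a common scale. For upper thickness there is no such bound, as the proof of Theorem 1.3(3) shows.

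### 5.1. Upper bound for the Hausdorff dimension

**Proposition 5.1.** *Let $(h_t)$ be a Langevin dynamics, $\alpha>2$ and $x\in S$. The following hold almost surely, where a negative bound on a dimension means that the set is empty.*

*(a) We have*
$$\limsup_n\sup_{t\le T}\max_{B\in\mathcal Q_n}\eta(B,t)\le2\sqrt2,\qquad \limsup_n\sup_{t\le T}\eta_n(x,t)\le2 .$$
*For the OU-GFF, $2\sqrt2$ can be replaced by $2$.*

*(b) The times with $\limsup_n\max_{B\in\mathcal Q_n}\eta(B,t)\ge\alpha$ have dimension at most $2-\alpha^2/4$.*

*(c) The times with $N$ distinct points satisfying $\Theta^-\ge\alpha$ have dimension at most $1-N(\alpha^2/4-1)$.*

*Proof.* Fix small $\varepsilon,\rho>0$, and consider the net of times of mesh $2^{-(2+\varepsilon)n}$ in $[0,T]$. By Lemma 4.1, for large $n$, replacing $t$ by the closest net time changes each $\eta(B,t)$ by at most $\varepsilon$.

Let $B_1,\dots,B_N\in\mathcal Q_n$ be at mutual distance at least $\rho$. By (2.1), $\sum_iH(B_i)$ is Gaussian under $\mathbf P$, with variance $Nn\log2+O_\rho(1)$. So at a given time, all $N$ squares satisfy $\eta\ge\alpha-2\varepsilon$ with probability at most $C2^{-nN(\alpha-2\varepsilon)^2/2}$.

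The expected number of net times at which this happens for some choice of the squares is therefore at most $C2^{n\kappa}$, where
$$\kappa=2+\varepsilon+2N-N(\alpha-2\varepsilon)^2/2 .$$
If $\kappa<0$, there are eventually no such net times. In general, the times that lie within one mesh of such a net time for infinitely many $n$ have dimension at most $\kappa/(2+\varepsilon)$.

Letting $\varepsilon,\rho\to0$ proves (c). The case $N=1$ proves (b) and the first bound in (a). For a fixed $x$, the term $2N$ is absent from $\kappa$, which gives the second bound.

For the OU-GFF, $H(B,\cdot)$ is Gaussian and its increments have variance at most $Cn|t-s|$. By Kolmogorov's criterion with a large moment, a net of mesh $2^{-\varepsilon n}$ suffices. The same count then gives the bound $2$. ∎

### 5.2. Lower bound for the Hausdorff dimension

**Proposition 5.2.** *Let $(h_t)$ be the SHEF, and let $\alpha>2$ satisfy $N(\alpha^2/4-1)<1$. Let $B^1,\dots,B^N\subset\operatorname{int}S$ be disjoint dyadic squares and $I$ a non-degenerate interval. Almost surely, the times $t\in I$ for which there are points $x_i\in B^i$ with $\Theta^-(x_i,t)>\alpha$ for all $i$ have dimension at least $1-N(\alpha^2/4-1)$.*

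*Proof.* We may assume that $I$ is compact, of length at most $1$. Take $a>\alpha$, $0<\delta<a-\alpha$ and
$$0<\beta<1-N\big(a^2/4+a\delta/2-1\big).$$
It suffices to obtain the lower bound $\beta$.

Write $H_k(x,t)=H(B_k(x),t)$. For $\mathbf z=(x_1,\dots,x_N,t)\in\prod B^i\times I$, put $Y_n(\mathbf z)=\sum_iH_n(x_i,t)$ and
$$E_n(\mathbf z)=\big\{|H_k(x_i,t)-ak\log2|\le\delta k\log2+L\ \text{ for all }i\text{ and }k\le n\big\}.$$
Define the random measure
$$\nu_n(d\mathbf z)=\mathbf 1_{E_n(\mathbf z)}\,e^{aY_n(\mathbf z)-\frac{a^2}2\operatorname{Var}Y_n(\mathbf z)}\,d\mathbf z .$$

*First moment.* Tilt the law by the exponential factor. By (2.1), $H_k(x_i,t)$ then has mean $ak\log2+O(1)$ and variance $k\log2+O(1)$. For large $L$, a union bound shows that $E_n(\mathbf z)$ has tilted probability at least $1/2$. So the expected mass of $\nu_n$ is bounded below.

*Second moment.* Let $\mathbf z'=(y_1,\dots,y_N,s)$, and let $k_i\le n$ be maximal with $2^{-k_i}\ge|x_i-y_i|\vee\sqrt{|t-s|}$. Put $Z=\sum_iH_{k_i}(x_i,t)$ and $\sigma=\sum_ik_i\log2$.

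On $E_n(\mathbf z)$, we have $1\le Ce^{a(a+\delta)\sigma-aZ}$. By (2.1), the variance of $Z$ and the three pairwise covariances of $Y_n(\mathbf z)$, $Y_n(\mathbf z')$ and $Z$ all equal $\sigma+O(1)$. The expected product of the densities of $\nu_n$ at $\mathbf z$ and $\mathbf z'$ is therefore at most
$$Ce^{a(a+\delta)\sigma-a^2\sigma/2}\le C\prod_i\big(|x_i-y_i|\vee\sqrt{|t-s|}\big)^{-a^2/2-a\delta}.$$
Integrating over the spatial variables gives
$$\mathbb E\iint\frac{\nu_n(d\mathbf z)\,\nu_n(d\mathbf z')}{|t-s|^\beta}\le C\int_0^1\tau^{-\beta-N(a^2/4+a\delta/2-1)}d\tau<\infty .$$

*Conclusion.* This bound also controls the second moment of the total mass. By the Paley–Zygmund and Markov inequalities, with positive probability a subsequence of the $\nu_n$ has mass bounded below and bounded energy.

A weak limit of this subsequence is non-zero, and its time marginal has finite $\beta$-energy. It is carried by the compact set $\mathcal K_L$ of those $\mathbf z$ such that, for all $i$ and $k$, some $B\in\mathcal Q_k$ containing $x_i$ satisfies
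$$H(B,t)\ge(a-\delta)k\log2-L .$$
By the energy method, the time projection of $\mathcal K_L$ has dimension at least $\beta$ with positive probability.

Changing finitely many of the independent processes $X_k(\cdot)$ changes all the $H(B,t)$, $t\in I$, by a bounded amount. So the event that the projection has dimension at least $\beta$ for some $L$ is a tail event, and has probability one. On $\mathcal K_L$, we have $\Theta^-(x_i,t)\ge a-\delta>\alpha$. ∎

### 5.3. Proofs of the results on the metric

*Proof of Theorem 1.1, part 3.* Since $Q>2$, Proposition 5.1(a) and (4.4) show that $\mathcal T_m(x,\cdot)$ and $\mathcal T_m(y,\cdot)$ tend to $0$ locally uniformly. By Lemma 4.3(b), $d_t(x,y)$ is a locally uniform limit of continuous functions of $t$. ∎

*Proof of Theorem 1.2, statements on the metric.* The condition $\gamma<2\sqrt2-2$ is equivalent to $Q>2\sqrt2$. In both cases of the theorem, Proposition 5.1(a) and (4.4) give $\sup_{x\in S,\,t\le T}\mathcal T_n(x,t)\to0$.

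By Lemma 4.3(b), $d_t(x,y)$ is continuous in $t$ for all $x,y$. By Lemma 4.3(a) and the triangle inequality, it is continuous in $(x,y)$, uniformly in $t\le T$. So it is jointly continuous, and no time is exceptional. ∎

*Proof of Theorem 1.3.* Note that
$$\frac{Q^2}4-1=\frac{1-\mathbf c}{24},\qquad 2-\frac{Q^2}4=\frac{23+\mathbf c}{24}.$$
The upper bounds follow from Proposition 4.4(a),(c) and Proposition 5.1(b),(c), with $\alpha=Q$. The lower bounds follow from Proposition 4.4(b),(c) and Proposition 5.2, with $\alpha=Q$, applied to all rational intervals.

For part 3, fix $\alpha\in(Q,2\sqrt2)$. For a dyadic square $B$ and an integer $n$, let $O(B,n)$ be the set of times at which some dyadic square $B'\subset B$ of level greater than $n$ has $\eta(B',t)>\alpha$. This set is open by continuity, and dense by Proposition 5.2 with $N=1$.

By Baire's theorem, the intersection of all the $O(B,n)$ is a dense $G_\delta$. At a time in this intersection, a nested choice of squares produces a point with $\Theta^+\ge\alpha$ in every dyadic square. These points are singular by Proposition 4.4(b). ∎

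## 6. The area measure

### 6.1. Continuity in the regular phase

*Proof of Theorem 1.2, statements on the measure.* For a Borel function $\varphi:S\to[1,2]$, put
$$F_\varphi=\gamma^{-1}\log\int_S\varphi\,dM_h .$$
This is an observable, with $\mu$ proportional to $\varphi M_h|_S$. The maximum of finitely many $F_\varphi$ is also an observable: it has the measure $\mu$ of a maximizer, by the touching argument used in Proposition 3.3. In all cases,
$$\omega(u)\le2\sup_xM_h(S\cap\square(x,u))\big/M_h(S).$$

Apply (2.2) with $q=Q/\gamma<4/\gamma^2$, and take a union bound over $O(u^{-2})$ squares. This gives
$$\mathbf P\Big(\sup_xM_h(S\cap\square(x,u))>u^{2\theta}\Big)\le Cu^{Q^2/2-2-2\theta q}.$$
Moreover, $\mathbf P(M_h(S)<2u^\theta)$ decays faster than any power of $u$. So for every $0<K<Q^2/2-2$, these observables have type $(1,\theta,K)$ for some $\theta>0$, with a common constant.

We can always take $K>0$, and we can take $K>2$ when $Q>2\sqrt2$. Hence Proposition 3.2 applies in both cases of the theorem. Apply it to $\varphi=1$ and to a countable dense family of continuous $\varphi$. The measures at rational times then extend to a weakly continuous process $M_t$, which is a modification of $M_{h_t}|_S$.

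Finally, consider
$$F^{(n)}=\max_{B\in\mathcal Q_n}F_{1+\mathbf 1_B}=\gamma^{-1}\log\Big(M_h(S)+\max_{B\in\mathcal Q_n}M_h(B)\Big).$$
At each fixed time, $F^{(n)}$ decreases almost surely to $F_1$, since $M_h$ has no atoms. The bounds of Proposition 3.2 are uniform in $n$, so the processes $\widetilde F^{(n)}(h_t)$ are tight in $C[0,T]$. The convergence is therefore uniform on $[0,T]$ in probability, and almost surely by monotonicity.

It follows that $\max_{B\in\mathcal Q_n}M_{h_t}(B)\to0$ uniformly over rational $t\le T$. By Fubini's theorem, the same holds over a set of times of full measure. Weak continuity then shows that no $M_t$ has an atom. ∎

### 6.2. Concentration for the Liouville dynamics

*Proof of Theorem 1.4.* The first assertion was just proved. Let $Q<2\sqrt2$. By stationarity and monotonicity in $I$, it suffices to treat $I=[0,T]$.

Write $h_t=\psi_t-v_t$, where $\psi$ solves the linear equation with the same noise and initial condition, and
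$$v_t=\pi\gamma\int_0^te^{-(t-s)A/2}M_{h_s}\,ds .$$
The law of $\psi$ is absolutely continuous with respect to that of the SHEF. So Proposition 5.2 applies to $\psi$.

Stationarity and the bound $\|e^{-uA/2}M\|_{L^2}\le Cu^{-1/2}M(\Sigma)$ show that $v_t\in L^2$ almost surely for each $t$. Thus, at rational times, $H^h(B,t)$ equals $H^\psi(B,t)$ minus the average of $v_t$ over $B$.

Put $m_k=\operatorname{ess\,sup}_{t\in I}\max_{B\in\mathcal Q_k}M_{h_t}(B)$, and suppose that $\mathfrak m=\lim m_k$ is finite. For $x\in\operatorname{int}S$, we bound the average of $v_t$ over $B_n(x)$ using the Gaussian bound on the heat kernel:

* the mass outside $S$ and the time lags larger than $1$ contribute at most $C(x)\int_IM_{h_s}(\Sigma)\,ds<\infty$;
* for $k<n$, the mass in $S$ at lags in $(4^{-k-1},4^{-k}]$ contributes at most $Cm_k$;
* the mass in $S$ at lags below $4^{-n}$ contributes at most $Cm_n$.

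Here $C$ depends only on $\gamma$. Summing these bounds, and using continuity in time, we get a constant $C_\gamma$ such that, for all $x\in\operatorname{int}S$ and $t\in I$,
$$\eta^h_n(x,t)\ge\eta^\psi_n(x,t)-C_\gamma\mathfrak m-o(1).$$

Suppose that $C_\gamma\mathfrak m<2\sqrt2-Q$. Apply Proposition 5.2 to $\psi$ with $N=1$ and all rational $\alpha\in(2,2\sqrt2)$. We find a point $(x,t)$, with $t$ in the interior of $I$, at which $h$ has lower thickness greater than $Q$. By Lemma 4.1, there is a rational $\delta>0$ such that, for all large $n$,
$$\eta^h_n(x,s)\ge Q+2\delta\qquad\text{whenever }|s-t|\le8^{-n}.$$

On the other hand, consider the set of $s\in I$ at which some $B\in\mathcal Q_n$ satisfies
$$M_{h_s}(B)<2^{\gamma n(\eta^h(B,s)-Q-\delta)}.$$
By (2.3), its expected Lebesgue measure decays faster than any power of $2^{-n}$. Almost surely, for every rational $\delta>0$, its measure is eventually smaller than $8^{-n}$.

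Hence $M_{h_s}(B_n(x))\ge2^{\gamma\delta n}$ on a set of times of positive measure. This gives $m_n\to\infty$, a contradiction. We conclude that $\mathfrak m\ge(2\sqrt2-Q)/C_\gamma$. ∎
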